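\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[KPZ on large torus]{KPZ on large torus: relaxation time and crossover in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
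We consider the KPZ equation with a smooth noise on a torus of side $L$, in any dimension and throughout the phase of very strong disorder. We determine the relaxation time up to constants and show that it is at most $L^{2-\alpha}$ with $\alpha>0$. The same time scale gives the order of the effective variance and of the stationary width. The height is asymptotically Gaussian exactly when time is large compared with this scale.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Fix $d\geq1$ and a smooth covariance function $R\geq0$ on $\R^d$ that vanishes for $|x|\geq r_0$. For $L\geq 2r_0$, let $\U$ solve the It\^o stochastic heat equation (SHE) on $\T_L^d=\R^d/L\Z^d$,
\begin{equation}\label{e.she}
\partial_t\U=\tfrac12\Delta\U+\U\xi,\qquad \EE[\xi(t,x)\xi(s,y)]=\delta(t-s)R_L(x-y),
\end{equation}
where $R_L=\sum_{k\in\Z^d}R(\cdot+kL)$. The value $L=\infty$ stands for the equation on $\R^d$. The height $h=\log\U$ solves the KPZ equation. We write $u(t;\nu)=\U(t,\cdot)/\int\U(t,x)dx$ for the normalized solution started from a probability measure $\nu$.

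For fixed $L<\infty$, Gu and Komorowski \cite{GK} proved that $u(t;\nu)$ approaches a unique invariant law $\pi_L$ exponentially fast, and that
\begin{equation}\label{e.GK}
\frac{h(t,x)+\gamma_Lt}{\sqrt t}\Rightarrow N(0,\sigma_L^2).
\end{equation}
They asked what happens when $L$ grows with $t$, and how $\sigma_L$ depends on $L$.

The answer below is expressed through one function. Let $\mathcal Z_t$ be the Green's function of \eqref{e.she} on $\R^d$ from $(0,0)$ to $(t,0)$, and put
\[
\gamma=-\lim_{t\to\infty}\tfrac1t\EE\log\mathcal Z_t,\qquad
\Lambda(\lambda)=\gamma\lambda+\lim_{t\to\infty}\tfrac1t\log\EE\mathcal Z_t^\lambda,\quad \lambda\in[0,1].
\]
Throughout the paper we assume \emph{very strong disorder}, that is, $\gamma>0$. In every dimension this holds once $R$ is multiplied by a large constant; see \cite{CTV,Lac}. Define a height scale $w(t)$ and a time scale $t_L$ by
\begin{equation}\label{e.scales}
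\frac1{w(t)}=\max\{\lambda\in[0,1]:\ t\Lambda(\lambda)\leq1\},\qquad t_L\,w(t_L)=L^2,
\end{equation}
with $t_\infty=\infty$. We measure the distance to equilibrium by
\[
\delta_L(t)=\sup_{\nu,F}\Big|\EE F(u(t;\nu))-\int Fd\pi_L\Big|,
\]
where $F$ ranges over the functions that are $1$-Lipschitz for the total variation distance.

\begin{theorem}\label{t.relax}
There are $\alpha>0$, depending only on $d$, and $c,C>0$, depending on $R$ and $d$, such that for all large $L$,
\begin{equation}\label{e.tL}
cL^{4/3}\leq t_L\leq CL^{2-\alpha},
\end{equation}
and
\begin{equation}\label{e.sync}
\EE\Big[1\wedge\sup_{\nu,\nu'}\|\log u(t;\nu)-\log u(t;\nu')\|_\infty\Big]\leq Ce^{-ct/t_L},\qquad t>0.
\end{equation}
Moreover, $\delta_L(t)\leq Ce^{-ct/t_L}$ for all $t>0$, while $\delta_L(t)\geq c$ for $1\leq t\leq ct_L$.
\end{theorem}

In the next statement $\asymp$ means equality up to factors depending on $R$ and $d$, and $h$ starts from $h(0,\cdot)=0$.

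\begin{theorem}\label{t.cross}
The following hold for all large $L$ and $t$.
\begin{itemize}
\item[(i)] $\sigma_L^2\asymp L^4/t_L^3$ and $\int\osc(\log u)\,\pi_L(du)\asymp L^2/t_L$.
\item[(ii)] $\Var h(t,0)\asymp w(t)^2$ for $t\leq t_L$, and $\Var h(t,0)\asymp\sigma_L^2t$ for $t\geq t_L$.
\item[(iii)] Let $t,L\to\infty$. If $t/t_L\to\infty$, then
\[
\frac{h(t,0)+\gamma_Lt}{\sigma_L\sqrt t}\Rightarrow N(0,1).
\]
If $t/t_L$ stays bounded, then $h(t,0)$, normalized to have mean zero and variance one, has no Gaussian limit point.
\end{itemize}
\end{theorem}

In particular, the relaxation time is of order $(L^2/\sigma_L)^{2/3}$, and its product with the stationary width is of order $L^2$. In every dimension the relaxation is faster than diffusive by a power of $L$, and the stationary interface has width at least $cL^\alpha$. In this sense the KPZ equation has no finite upper critical dimension.

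We do not prove that $\log t_L/\log L$ converges, and the value of $\alpha$ given by the proof is very small. Nothing is claimed when $\gamma=0$.

\subsection{Context}

The mixing argument of \cite{GK} follows Sinai \cite{Sin}, and Rosati \cite{Ros} obtained synchronization from the contraction of Hilbert's projective metric. Both arguments use positivity of the Green's function over a fixed time, and their constants deteriorate as $L$ grows. For $d=1$ and space-time white noise, Dunlap, Gu and Komorowski \cite{DGK} used the Brownian invariant measure to prove $\sigma_L^2\asymp L^{-1/2}$ and to find the order of the height variance when $t\gtrsim L^{3/2}$. For integrable models in $d=1$, the scale $t\sim L^{3/2}$ is understood in detail \cite{BL,BLL,ACS}. See \cite{GK2} for a survey. We know of no published result that gives the order of the relaxation time in strong disorder for $d\geq2$, where no invariant measure is known explicitly.

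Theorem~\ref{t.cross} is a form of the scaling hypothesis of Family and Vicsek \cite{FV}. The relation between width and relaxation time is the KPZ scaling relation. In first passage percolation, Chatterjee \cite{Cha} and Auffinger and Damron \cite{AD} proved that relation assuming the existence of suitable exponents.

Whether the strong disorder phase remains rough in high dimensions has long been disputed. On trees the free energy has bounded fluctuations \cite{DS}, and L\"assig and Kinzelbach \cite{LK} argued that the dynamics is diffusive for $d\geq4$. Simulations \cite{PP} and recent heuristic bounds \cite{LGO} point the other way.

Several tools come from earlier work. Coarse graining with fractional moments goes back to Comets and Vargas \cite{CV}, and our use of it to bound the mean is in the spirit of Alexander \cite{Ale}. The convexity inequality \eqref{e.chen} is due to Chen \cite{Che}, and was applied to polymers by Liu and Xie \cite{LX}. Lemma~\ref{l.pos} adapts the counting of rare favorable regions by Junk \cite{Jun} and by Junk and Lacoin \cite{JL}. Inequality \eqref{e.BK} plays the role that the van den Berg--Kesten inequality \cite{BK} has in the study of disjoint geodesics, for instance in \cite{BHS}.

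\subsection{Organization of the paper}

Section~\ref{s.ideas} introduces the polymer and states the two main steps. Section~\ref{s.cg} contains the coarse graining estimates. The first step, a doubling property of $\Lambda$, is proved in Section~\ref{s.doubling}. The second, a Doeblin condition on the time scale $t_L$, is proved in Section~\ref{s.torus}. Section~\ref{s.proofs} deduces the theorems. Two lemmas on the polymer path are in the appendix.

\section{Ideas of the proof}\label{s.ideas}

\subsection{Directed polymer and fractional moments}

When $L<\infty$ we regard $\xi$ as a periodic field on $\R^d$, and we usually omit $L$ from the notation. For a path $X$, let
\[
H_{s,t}(X)=\int_s^t\xi(r,X_r)dr+\big(\gamma-\tfrac12R(0)\big)(t-s).
\]
The constant $\gamma$ here is that of the whole space, for every $L$. Let $W_{s,t}(x,y)$ be the average of $e^{H_{s,t}}$ over the Brownian bridge from $(s,x)$ to $(t,y)$. With $p_t$ the heat kernel of $\R^d$, set
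\[
G_{s,t}(x,y)=p_{t-s}(x-y)W_{s,t}(x,y),\qquad W_t=W_{0,t}(0,0),\qquad Z_t=G_{0,t}1(0).
\]
As integral operators, $G_{s,t}G_{t,t'}=G_{s,t'}$. By the Feynman--Kac formula and time reversal, $\log Z_t$ has the law of $h(t,0)+\gamma t$ for flat initial data. We write $Z_t[A]$ and $W_t[A]$ for the contribution of a set $A$ of paths. The \emph{polymer measure} is $A\mapsto Z_t[A]/Z_t$.

The noise is independent on disjoint time intervals, and on spatial sets at distance at least $r_0$ in $\T_L^d$. It is also \emph{shear invariant}: $\xi(r,x+\phi_r)$ has the law of $\xi$ for each deterministic continuous $\phi$. Hence the law of the field $W_{s,t}(x,y)$ is invariant under separate translations of $x$ and $y$. Jensen's inequality and Kolmogorov's criterion give the standard bound
\begin{equation}\label{e.local}
\sup_L\ \sup_{1\leq t\leq t_0}\EE\sup_{x,y\in[0,1]^d}W_{0,t}(x,y)^q<\infty,\qquad q\in\R,\ t_0<\infty.
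\end{equation}

We use two Gaussian inequalities. Let $Z=\int\exp(\mathcal H(\omega)-\frac12\Var\mathcal H(\omega))\,m(d\omega)$, where $\mathcal H$ is a centered Gaussian field of bounded variance and $m$ is a finite positive measure.

\emph{Kahane's inequality} \cite{Kah}: for $\theta\in[0,1]$, the moment $\EE Z^\theta$ does not increase if the covariance of $\mathcal H$ is increased pointwise.

\emph{Chen's inequality} \cite[Theorem 1]{Che}:
\begin{equation}\label{e.chen}
\Phi(\theta)=\theta^{-1}\log\EE Z^\theta\quad\text{is convex on }\R.
\end{equation}
Here $\Phi(0)=\EE\log Z$ and $\Phi'(0)=\frac12\Var\log Z$. Chen's theorem is stated with a convex function of finitely many independent Gaussians in place of $\log Z$. It applies to the logarithm of the conditional expectation of $Z$ given $n$ Gaussian coordinates. All positive and negative moments converge as $n\to\infty$, by Jensen's inequality, which gives \eqref{e.chen}.

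The variable $W_{t+s}$ is an average over $z$ of $W_{0,t}(0,z)W_{t,t+s}(z,0)$. So by Jensen's inequality, $\EE\log W_t$ and $\log\EE W_t^\theta$ are superadditive in $t$ for $\theta\in[0,1]$. Thus the limits in the introduction exist, and
\begin{equation}\label{e.super}
\Lambda_L(\theta):=\lim_{t\to\infty}\tfrac1t\log\EE W_t^\theta=\sup_{t>0}\tfrac1t\log\EE W_t^\theta\leq\Lambda_\infty(\theta)=\Lambda(\theta),
\end{equation}
where the inequality is Kahane's. The function $\Lambda$ is nonnegative, convex and continuous, with $\Lambda(1)=\gamma$. For $L=\infty$ we have $\EE\log W_t=o(t)$, so \eqref{e.chen} shows that
\begin{equation}\label{e.quad}
\Lambda(\theta)/\theta^2\quad\text{is nondecreasing}.
\end{equation}

\subsection{The doubling property}

The first step is a bound in the direction opposite to \eqref{e.quad}.

\begin{theorem}\label{t.doubling}
We have $\Lambda>0$ on $(0,1]$, and $\limsup_{\lambda\to0}\Lambda(2\lambda)/\Lambda(\lambda)$ is bounded by a constant depending only on $d$.
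\end{theorem}

Together with \eqref{e.quad}, this gives $\chi=\chi(d)>0$ and $c=c(R)>0$ such that
\begin{equation}\label{e.w}
c(t'/t)^\chi\leq w(t')/w(t)\leq(t'/t)^{1/2},\qquad 1\leq t\leq t'.
\end{equation}

The mechanism is the following. A positive value of $\Lambda(\lambda)$ supplies rare time blocks in which a path gains a large amount of energy. Suppose $\Lambda$ dropped too quickly below $\lambda$. Then the free energy would fluctuate little over a long range of times, and the cumulative mass issued from the polymer path would be nearly constant on most dyadic scales. Inserting a rare block into the path creates a jump that is visible on all these scales, so the insertion time can almost be read off the new environment. Different insertion times therefore give almost disjoint events. There are so many of them that their probabilities would add up to more than one.

\subsection{Coalescence}

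For $L<\infty$ let
\[
\G_{s,t}(x,y)=L^d\sum_{k\in\Z^d}G_{s,t}(x,y+kL),
\]
viewed as a kernel with respect to the uniform probability measure on $\T_L^d$. Its logarithm fluctuates by a power of $L$ at times of order $t_L$. Nevertheless, with positive probability the kernel is within a bounded factor of a kernel of rank one.

\begin{theorem}\label{t.doeblin}
There is $c>0$ such that for all large $L$, with probability at least $c$, the kernel $\G=\G_{0,3t_L}$ satisfies
\[
\G(x,y)\G(x',y')\leq5\,\G(x,y')\G(x',y)\qquad\text{for all }x,x',y,y'\in\T_L^d.
\]
\end{theorem}

The two Gaussian inequalities show that when the free energy is unusually large, any two nearly optimal paths spend a long time within distance $r_0$ of each other. This is true in every dimension, although independent random walks would avoid each other for $d\geq3$. Each encounter gives the paths a chance to exchange their futures, and the exchanges erase the dependence between starting points and endpoints.

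\section{Coarse graining of fractional moments}\label{s.cg}

In this section $L$ is arbitrary and constants depend only on $d$. Fix $\lambda\in(0,1]$ and $\tau\geq1$. Let $\ell=\sqrt{\tau/\lambda}$ and $Q_z=\ell z+[0,\ell)^d$ for $z\in\Z^d$, and define
\[
D=D(\lambda,\tau)=\log\EE\exp\Big(\lambda\sup_{x,y\in Q_0}|\log W_{0,\tau}(x,y)|\Big).
\]
By shear invariance, $Q_0\times Q_0$ may be replaced by any product of two cubes of side $\ell$. Consider the random matrices
\[
S^+(z,z')=\ell^d\sup_{Q_z\times Q_{z'}}G_{0,\tau},\quad
S^-(z,z')=\ell^d\inf_{Q_z\times Q_{z'}}G_{0,\tau},\quad
I_t(z,z')=\ell^{-d}\int_{Q_z\times Q_{z'}}G_{0,t}.
\]
In a product of such matrices, the factors refer to consecutive time intervals and are independent. Since $\ell^dp_\tau(\ell x)=(2\pi\lambda)^{-d/2}e^{-|x|^2/2\lambda}$, we have for $0<\theta\leq\lambda$
\begin{equation}\label{e.S}
\EE S^+(0,z)^\theta\leq Ce^{(D-c|z|^2)\theta/\lambda},\qquad
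\EE S^-(0,z)^{-\theta}\leq Ce^{(D+C|z|^2)\theta/\lambda}.
\end{equation}
We repeatedly use $(\sum a_i)^\theta\leq\sum a_i^\theta$. For example, $S^-(0,0)\leq G_{0,\tau}1\leq\sum_zS^+(0,z)$ on $Q_0$, so
\begin{equation}\label{e.flat}
\EE\exp\Big(\lambda\sup_{Q_0}|\log G_{0,\tau}1|\Big)\leq Ce^{D(\lambda,\tau)}.
\end{equation}

\begin{lemma}\label{l.cg}
Let $0<\theta\leq\lambda$ and $t\geq\tau$, and put $\Gamma=1+\frac\theta\lambda D(\lambda,\tau)+\log\frac{t\lambda}{\tau\theta}$. Then
\begin{align}
\EE I_t(0,z)^\theta&\leq Ce^{2\theta D/\lambda}e^{-\theta|\ell z|^2/6t}\,\EE W_{t+2\tau}^\theta,\label{e.Iup}\\
\textstyle\sum_z\EE I_t(0,z)^\theta&\geq c(\theta/\lambda)^{d/2}e^{-\theta D/\lambda}e^{\Lambda_L(\theta)(t+\tau)},\label{e.Ilow}\\
\log\EE W_t^\theta&\geq\Lambda_L(\theta)(t-\tau)-C\Gamma\qquad\text{if }t\geq3\tau,\label{e.Wlow}\\
D(\theta,t)&\leq C_0\big[\Gamma+t|\Lambda_L(\theta)|+t|\Lambda_L(\theta/2)|\big]\qquad\text{if }t\geq5\tau.\label{e.prop}
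\end{align}
\end{lemma}

\begin{proof}
We have $\ell^dG_{0,t+2\tau}(0,\ell z)\geq S^-(0,0)I_t(0,z)S^-(z,z)$. Take the moment of order $\theta$, and use $\EE(S^-)^\theta\geq1/\EE(S^-)^{-\theta}$ with \eqref{e.S}. This gives \eqref{e.Iup}.

Next, $\ell^dG_{0,k(t+\tau)+\tau}(0,0)$ is at most the $(0,0)$ entry of $S^+I_tS^+\cdots I_tS^+$, with $k$ factors $I_t$. Taking moments and letting $k\to\infty$,
\[
e^{\Lambda_L(\theta)(t+\tau)}\leq\sum_z\EE S^+(0,z)^\theta\sum_z\EE I_t(0,z)^\theta.
\]
This gives \eqref{e.Ilow}. Combining \eqref{e.Iup} and \eqref{e.Ilow} at time $t-2\tau$ gives \eqref{e.Wlow}.

For \eqref{e.prop}, let $s=t-2\tau$. On $Q_0\times Q_0$ we have $|\theta\log(\ell^dp_t)|\leq C\Gamma$ and
\[
S^-(0,0)I_s(0,0)S^-(0,0)\leq\ell^dG_{0,t}\leq(S^+I_sS^+)(0,0).
\]
By \eqref{e.S}, \eqref{e.Iup} and \eqref{e.super}, the right side has moment of order $\theta$ at most $e^{C\Gamma+t\Lambda_L(\theta)}$. By Jensen's inequality, the left side has moment of order $-\theta$ at most $e^{C\Gamma}\EE W_s^{-\theta}$. Convexity \eqref{e.chen} at the points $-\theta,\theta/2,\theta$ gives
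\[
\log\EE W_s^{-\theta}\leq3\log\EE W_s^\theta-8\log\EE W_s^{\theta/2},
\]
and we bound these two terms by \eqref{e.super} and \eqref{e.Wlow}. Finally, a cube of side $\sqrt{t/\theta}$ is covered by $e^{C\Gamma}$ cubes of side $\ell$.
\end{proof}

\section{Doubling property of the Lyapunov exponent}\label{s.doubling}

Throughout this section $L=\infty$.

\subsection{Positivity}

\begin{lemma}\label{l.pos}
We have $\Lambda(\lambda)>0$ for all $\lambda\in(0,1]$.
\end{lemma}

\begin{proof}
Suppose that $\lambda_c=\max\{\lambda:\Lambda(\lambda)=0\}$ is positive. Since $\Lambda(1)=\gamma$, we have $\lambda_c<1$. Constants in this proof may depend on $R$ and on the exponents. Take $\lambda=\tau=1$ in Section~\ref{s.cg}, and put
\[
J_{s,t}(z,z')=\inf_{x\in Q_z}\int_{Q_{z'}}G_{s,t}(x,y)dy,\qquad J_t(z)=J_{0,t}(0,z).
\]
Then $J_{s,t'}(z,z'')\geq J_{s,t}(z,z')J_{t,t'}(z',z'')$ and $S^-(0,0)I_{t-1}(0,z)\leq J_t(z)\leq I_t(0,z)$. For $t\geq2$, Lemma~\ref{l.cg} gives
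\begin{equation}\label{e.J}
\sum_z\EE J_t(z)^\theta\geq ce^{\Lambda(\theta)t},\qquad \EE J_t(z)^\theta\leq Ce^{\Lambda(\theta)t-\theta|z|^2/6t}.
\end{equation}
All times below are integers.

\emph{Step 1.} For $y>0$,
\begin{equation}\label{e.max}
\PP[J_t(z)\geq e^y\text{ for some }t\geq1,\ z\in\Z^d]\leq e^{-\lambda_cy}.
\end{equation}
Indeed, let $q$ be this probability with $t$ and $|z|$ restricted to be at most $n$. Restart at the first success, $k$ times. With probability at least $q^k$ we obtain $J_t(z)\geq e^{ky}$ for some $t,|z|\leq kn$. By \eqref{e.J}, $q^k\leq C(kn)^{d+1}e^{-\lambda_cky}$. Let $k\to\infty$ and then $n\to\infty$.

\emph{Step 2.} For each $\theta\in(\lambda_c,1)$ there are $t_0$, $z_0$ and $y_0\geq1$ such that $\PP[J_{t_0}(z_0)>e^{y_0}]>e^{-\theta y_0}$. Otherwise the moments of order $\theta'\in(\lambda_c,\theta)$ would be bounded uniformly in $t$ and $z$. By the second bound in \eqref{e.J}, their sum over $z$ would grow polynomially, contradicting the first.

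The Green's functions with Dirichlet condition on large balls are continuous and increase to $G$. By Dini's theorem, there is therefore an event $\mathcal A\subset\{J_{t_0}(z_0)>e^{y_0}\}$ that depends on the noise in a bounded region and has probability at least $e^{-\theta y_0}$.

\emph{Step 3.} Put
\[
a_1=\frac{2(d+1)}{\lambda_c},\qquad\eps=\frac1{4a_1},\qquad a_2=\frac{d+1}\eps,\qquad a_3=a_2+\frac{2d+3}{\lambda_c},
\]
and apply Step 2 with $\theta-\lambda_c<1/(3a_3)$. Let $t$ be large. Sums in this step run over $t\leq s\leq2t$ and $|z|\leq t$. By \eqref{e.J}, $\sum\EE J_s(z)^{\lambda_c-\eps}\geq ct$, and the values of $J_s(z)$ outside $[t^{-a_1},t^{a_2}]$ contribute $O(1)$. So there is $v\in[-a_1\log t-1,a_2\log t]$ with
\[
\sum\PP[J_s(z)\geq e^v]\geq\frac{ct}{\log t}\,e^{-(\lambda_c-\eps)v}\geq t^{1/2}e^{-\lambda_cv}.
\]
Let $m=\lceil a_3\log t/y_0\rceil$. Let $\mathcal A(s,z)$ be the event that the translates of $\mathcal A$ by $(s+jt_0,z+jz_0)$ occur for all $0\leq j<m$. It is independent of $J_s(z)$. By Step 2 and \eqref{e.max}, its probability $p$ satisfies $e^{-\theta my_0}\leq p\leq t^{-\lambda_ca_3}$.

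The pairs $(s,z)$ split into $O(m^{d+1})$ classes, within each of which the events $\mathcal A(s,z)$ are independent. Apply Bonferroni's inequality in the best class. The probability that $\{J_s(z)\geq e^v\}\cap\mathcal A(s,z)$ occurs for some $(s,z)$ is at least
\[
cm^{-d-1}p\,t^{1/2}e^{-\lambda_cv}-Ct^{2d+2}p^2\geq p\,t^{1/3}e^{-\lambda_cv}.
\]
By \eqref{e.max}, it is at most $e^{-\lambda_c(v+my_0)}$. Hence $t^{1/3}\leq Ct^{(\theta-\lambda_c)a_3}$, which is false for large $t$.
\end{proof}

\subsection{Favorable blocks}

Let $T(\lambda)=1/\Lambda(\lambda)$. Fix $\kappa=\kappa(d)\leq1/3$ with $C_0\kappa\leq1/2$. By \eqref{e.quad}, $T(\kappa\lambda)\geq\kappa^{-2}T(\lambda)$. The main estimate of this section is the following.

\begin{proposition}\label{p.key}
There are $C_1,K_0$, depending only on $d$, and $\lambda_0>0$, depending on $R$, with the following property. Let $\lambda\leq\lambda_0$, $\tau=T(\lambda)$ and $K\geq K_0$. Suppose that
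\[
D(\lambda,\tau)\leq K,\qquad\lambda\log\tau\leq K,\qquad T(\kappa\lambda)\leq e^K\tau,\qquad T(\kappa^2\lambda)\geq K^8T(\kappa\lambda).
\]
Then $T(\lambda/K)\leq e^{C_1K}\tau$.
\end{proposition}

The proof occupies this subsection and the next two. It involves constants $B,A,C_2,C_1,K_0,\lambda_0$, chosen in that order. The letters $c,C$ denote constants that depend only on $d$, and not on these choices. Set
\[
M=K/\lambda,\qquad\theta=\kappa\lambda,\qquad b=K^8T(\theta),\qquad\rho_2=K\sqrt{bM},\qquad\rho_1=K^{-3}\rho_2.
\]
Then $\log b\leq CM$, and $\rho_1\geq r_0+\sqrt d$ if $\lambda_0$ is small. For $b/2\leq t\leq b$, \eqref{e.prop} gives $D(\kappa^2\lambda,t)\leq CK$. Covering the ball $\B(0,2\rho_2)$ by $K^C$ cubes, we obtain
\begin{equation}\label{e.buffer}
\EE\sup_{x,y\in\B(0,2\rho_2)}|\log W_{0,t}(x,y)|\leq CM,\qquad b/2\leq t\leq b.
\end{equation}

\begin{lemma}\label{l.block}
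For each $A\geq1$ there is $C_A\geq1$ such that, for $K$ large, some time $s\leq K^2T(\theta)$ satisfies
\begin{equation}\label{e.block}
\PP\big[Z_s[\sup|X|\leq\rho_1]\geq e^{AM}\big]\geq e^{-C_AK}.
\end{equation}
\end{lemma}

\begin{proof}
Use the cubes $Q_z$ associated with $(\lambda,\tau)$, and note that $\Lambda(\theta)\tau\leq1$. Let $k\geq1$ with $k\tau\leq K^2T(\theta)$, so that $k\leq K^2e^K$. Bound the first interval of length $\tau$ by $S^+$, and the rest by \eqref{e.Iup}. This gives
\begin{equation}\label{e.boxup}
\EE\sup_{x\in Q_0}\Big(\int_{Q_z}G_{0,k\tau}(x,y)dy\Big)^\theta\leq e^{\Lambda(\theta)k\tau+CK-c|z|^2/k}.
\end{equation}
For $k\geq3$, Jensen's inequality and \eqref{e.Wlow} give $\EE Z_{k\tau}^\theta\geq e^{\Lambda(\theta)k\tau-CK}$.

Let $y=AM+1$. We can therefore choose $k_*\geq3$ such that $\Lambda(\theta)k_*\tau\leq CAK$ and $\EE Z_{k_*\tau}^\theta\geq2e^{\theta y}$. Put
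\[
\zeta=\min\{k:Z_{k\tau}\geq e^y\},\qquad m_k(z)=\int_{Q_z}G_{0,k\tau}(0,x)dx.
\]
At least half of $\EE Z_{k_*\tau}^\theta$ comes from the event $\{\zeta\leq k_*\}$. Split the mass at time $\zeta\tau$ into cubes, and apply \eqref{e.boxup} to the remaining time. We get
\[
\sum_{k\leq k_*}\sum_z\EE[m_k(z)^\theta;\zeta=k]\geq e^{-CK}.
\]
By \eqref{e.boxup}, the terms with $|z|\geq e^K$ are negligible. So a single pair $(k,z)$ contributes at least $e^{-CK}$.

On $\{\zeta=k\}$ we have $m_k(z)\leq e^y\sum_{z'}S^+(z',z)$, where $S^+$ refers to the $k$-th interval. Hence $\EE[m_k(z)^{2\theta};\zeta=k]\leq e^{CAK}$. The Cauchy--Schwarz inequality now gives $\PP[Z_s\geq e^y]\geq e^{-CAK}$ for $s=k\tau$.

Finally $\theta\rho_1^2/s\geq\kappa K^3$. By Lemma~\ref{l.path}, the probability that the paths leaving $\B(0,\rho_1)$ contribute more than $1$ to $Z_s$ is at most $e^{CAK-cK^3}$.
\end{proof}

\subsection{Quiet scales along the polymer}

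Suppose, for a contradiction, that $T(\lambda/K)>e^{C_1K}\tau$. Let $N=\lceil C_2K\rceil$ with $C_2\geq1$. Take $C_1$ so large that $2^{N+4}b\leq e^{C_1K}\tau$, and $\lambda_0$ so small that $M\geq2N$. Since $\lambda/K=1/M$, \eqref{e.prop} gives
\begin{equation}\label{e.range}
D(1/M,t)\leq CN,\qquad b\leq t\leq2^{N+4}b.
\end{equation}

\emph{Until the end of the proof of Proposition~\ref{p.key}, the time indices of $G$, $W$, $Z$ and $X$ are measured in units of $b$.} Let $\eta=s/b\leq K^{-6}$, with $s$ from Lemma~\ref{l.block}.

By \eqref{e.flat} and \eqref{e.range}, $\EE|\log Z_n|\leq CNM$ for $n\leq2^{N+4}$. So we can fix an integer $n\in[2^{N+3},2^{N+4})$ with
\begin{equation}\label{e.n}
\EE\log Z_{n+1}-\EE\log Z_n\leq M.
\end{equation}
Let $\QQ$ be the joint law of the noise on $[0,n]$ and of a path $X$ drawn from its polymer measure. For real $a$ and integer $l\geq a$, define
\[
g_a=G_{a,n}1,\qquad\Sigma_{a,l}=\sum_{k\in\Z\cap[a,l]}G_{a,k}1,\qquad Y_{a,l}=\log\frac{\Sigma_{a,l}(X_a)}{g_a(X_a)},
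\]
where $G_{a,a}1=1$. Given the noise, $X$ is a Markov process with transition densities $G_{a,a'}(x,x')g_{a'}(x')/g_a(x)$. Since $G_{a,a'}\Sigma_{a',l}\leq\Sigma_{a,l}$, the process $a\mapsto e^{Y_{a,l}}$ is a supermartingale.

Let $\mathcal I=\{2^N,\dots,2^{N+1}-1\}$ and $\psi=p_{b-s}1_{\B(0,2\rho_2)}$. For $i\in\mathcal I$, $0\leq k<N$ and $r=2^k$, we call the level $k$ \emph{quiet at $i$} if
\begin{align}
&\int\psi(y-X_i)\Sigma_{i,i+4r}(y)dy\leq e^{BM}\int\psi(y-X_i)\Sigma_{i,i+r-1}(y)dy,\label{e.Q1}\\
&Y_{j+\eta,\,i}\leq Y_{i,i+r}+BM\quad\text{for all integers }j\in[i-2r,i).\label{e.Q2}
\end{align}

\begin{lemma}\label{l.quiet}
Under $\QQ$, with $i$ uniform in $\mathcal I$, the expected number of levels that are not quiet at $i$ is at most $CN/B$.
\end{lemma}

\begin{proof}
Let $V$ be the supremum of $|\log G_{a,l}1(x)|$ over integers $0\leq a\leq l\leq n$ and $|x|\leq\sup|X|+2\rho_2$. We first show that $\EE_\QQ V\leq CNM$. Tile $\R^d$ by cubes of side $\sqrt{bM}$, and let $V_z$ be the same supremum with $x$ in the cube of index $z$. By \eqref{e.flat} and \eqref{e.range}, $\EE e^{V_z/M}\leq e^{CN}$. Moreover,
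\[
\frac VM\leq\log\sum_z\frac{e^{V_z/M}}{(1+|z|)^{d+1}}+C\log\Big(2+\frac{\sup|X|+2\rho_2}{\sqrt{bM}}\Big).
\]
The first term has mean at most $CN$ by Jensen's inequality. So does the second, by Lemma~\ref{l.path}.

The function $r\mapsto\log\int\psi(y-X_i)\Sigma_{i,i+r}(y)dy$ is nondecreasing, and its total increase is at most $V+\log(n+1)$. The intervals $[2^k-1,2^{k+2}]$ have bounded overlap. Hence the expected number of levels at which \eqref{e.Q1} fails is at most $CN/B$.

For \eqref{e.Q2}, let $Y^*$ be the maximum of $Y_{a,i+r}$ over $a=i-2r$, $a=i$ and the times $a=j+\eta$ between them. Then $Y^*-Y_{i,i+r}$ is nonnegative, and it exceeds $BM$ if \eqref{e.Q2} fails. Doob's inequality gives $\EE_\QQ[Y^*-Y_{i-2r,i+r}]\leq1$.

Let $f(r)$ be the average of $\EE_\QQ Y_{i,i+r}$ over $i\in\mathcal I$. It is nondecreasing in $r$, and $|\EE_\QQ Y_{a,l}|\leq CNM$ for all integers $a\leq l$. Shifting $i$ by $2r$, we see that the average of $\EE_\QQ[Y^*-Y_{i,i+r}]$ is at most
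\[
1+f(3r)-f(r)+Cr2^{-N}NM.
\]
The sum of these bounds over $r=2^k$, $k<N$, is at most $CNM$. Markov's inequality completes the proof.
\end{proof}

\subsection{Inserting a favorable block}

Now take the noise $\xi$ on $[0,n+1]$. For $i\in\mathcal I$, let $\xi^i$ be the noise on $[0,n]$ obtained by deleting the block $[i,i+1]$ and closing the gap. It is independent of the deleted block. A superscript $i$ marks the objects built from $\xi^i$. In particular $Z^i$ is its partition function and $\mu^i$ its polymer measure. Objects without a superscript are built from $\xi$, so that
\[
g_i^i=G_{i+1,n+1}1,\qquad\Sigma^i_{i,i+r}=\Sigma_{i+1,i+1+r},\qquad\Sigma^i_{a,i}=\Sigma_{a,i}.
\]
Let $Z\langle i,x\rangle$ be the contribution to $Z_{n+1}$ of the paths that stay outside $\B(x,2\rho_1)$ during $[i,i+\eta]$. Let $\square(x)$ be the unit lattice cube containing $x$.

A path $X$ on $[0,n]$ is a \emph{witness for $i$} if the following hold.
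\begin{itemize}
\item[(a)] The event in \eqref{e.block}, translated to start at $(i,X_i)$, occurs in $\xi$.
\item[(b)] $|\log W_{i+\eta,i+1}(x,y)|\leq BM$ for all $x,y\in\B(X_i,2\rho_2)$.
\item[(c)] $Z\langle i,X_i\rangle\leq e^{BM}Z^i$ and $|\log Z^i|\leq N^2M$.
\item[(d)] $\diam X([j,j+\eta])\leq\rho_1$ and $\diam X([j,j+1])\leq\rho_2$ for all integers $j<n$.
\item[(e)] $\varphi(X_i)\leq e^M\int_{\square(X_i)}\varphi$ for $\varphi=g_i^i$ and for $\varphi=\Sigma^i_{i,i+2^k}$, $0\leq k<N$.
\item[(f)] At least $9N/10$ levels are quiet at $i$ for the pair $(\xi^i,X)$.
\end{itemize}

\begin{lemma}\label{l.many}
If $B=B(d)\geq1$ is large, then
\[
\sum_{i\in\mathcal I}\EE\,\mu^i(\text{witnesses for }i)\geq2^{N-1}e^{-C_AK}.
\]
\end{lemma}

\begin{proof}
Choose $i$ uniformly and draw $X$ from $\mu^i$. Given $(i,\xi^i,X)$, condition (a) depends on the noise in $[i,i+\eta]\times\B(X_i,\rho_1)$. The other conditions do not involve the noise in $[i,i+\eta]\times\B(X_i,2\rho_1)$. So (a) is independent of them, and it suffices to show that (b)--(f) hold with probability at least $1/2$.

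Conditions (b) and (f) fail with probability at most $C/B$, by \eqref{e.buffer} and Lemma~\ref{l.quiet}. Condition (d) fails with probability at most $e^{CN-cK^2}$, by Lemma~\ref{l.path} with exponent $1/M$ and \eqref{e.range}. Condition (e) fails with probability at most $(N+1)C_Re^{-M/2}$, by Lemma~\ref{l.density}. The second part of (c) fails with probability at most $C/N$.

For the first part of (c), we have $Z\langle i,X_i\rangle\leq Z_{n+1}$ and
\[
\frac{Z_{n+1}}{Z^i}\geq\int\mu^i(dX)\ \inf_{y\in\square(X_i)}G_{i,i+1}(X_i,y)\ \frac{\int_{\square(X_i)}g_i^i}{g_i^i(X_i)}.
\]
By Jensen's inequality, \eqref{e.buffer} and Lemma~\ref{l.density}, the negative part of $\log(Z_{n+1}/Z^i)$ has mean at most $CM$ when $\lambda_0$ is small. By \eqref{e.n}, so does the positive part. Hence this condition fails with probability at most $C/B$.
\end{proof}

By (a) and (b), a witness satisfies $G_{i,i+1}(X_i,y)\geq e^{(A-B-C)M}$ for $y\in\square(X_i)$. Fix $A$ so that this bound is at least $e^{10BM}$. Then each function $\varphi$ in (e) satisfies
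\begin{equation}\label{e.gain}
G_{i,i+1}\varphi(X_i)\geq e^{9BM}\varphi(X_i).
\end{equation}

The rest of the argument holds for almost every realization of $\xi$. For an integer $v$ and a set $\mathcal S$ of levels, let $\mathcal J(v,\mathcal S)$ consist of those $i\in\mathcal I$ for which $\lfloor M^{-1}\log Z^i\rfloor=v$ and
\[
\mu^i(\text{witnesses for $i$ whose set of quiet levels is }\mathcal S)>2e^{-M}.
\]

\begin{lemma}\label{l.few}
If $j<i$ belong to $\mathcal J(v,\mathcal S)$ and $k\in\mathcal S$, then $i-j\notin[2^k,2^{k+1})$.
\end{lemma}

\begin{proof}
Suppose that $r\leq i-j<2r$ with $r=2^k$. Fix a witness for $j$ for which $k$ is quiet, and let $z$ be its position at time $j$. Let $\mathcal W$ be the set of witnesses for $i$ for which $k$ is quiet. We show that $\mu^i(\mathcal W)\leq2e^{-M}$, which is a contradiction.

First consider the paths of $\mathcal W$ that stay outside $\B(z,2\rho_1)$ during $[j,j+\eta]$. By \eqref{e.gain} with $\varphi=g_i^i$, their contribution to $Z^i$ is at most $e^{-9BM}Z\langle j,z\rangle$. By (c) for $j$, this is at most $e^{-8BM}Z^j\leq e^{-M}Z^i$.

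Let $a=j+\eta$ and $\B=\B(z,2\rho_2)$. By (d), the remaining paths of $\mathcal W$ satisfy $|X_a-z|\leq3\rho_1$ and $X_{j+1}\in\B$. By \eqref{e.Q2} and \eqref{e.gain}, they also satisfy
\[
1\leq e^{-8BM}\ \frac{g_a^i(X_a)}{\Sigma_{a,i}(X_a)}\cdot\frac{G_{i,i+1}\Sigma_{i+1,i+1+r}(X_i)}{g_i^i(X_i)}.
\]
Multiply the right side by $1_\B(X_{j+1})$ and take its expectation under $\mu^i$ given $X_a=x$. The factors $g^i$ cancel against those in the transition densities. Since $j+r\leq i<j+2r$, the result is at most
\begin{equation}\label{e.ratio}
e^{-8BM}\ \frac{\int_\B G_{a,j+1}(x,y)\Sigma_{j+1,j+1+4r}(y)dy}{\int_\B G_{a,j+1}(x,y)\Sigma_{j+1,j+r}(y)dy}.
\end{equation}
We have $\rho_1\rho_2/b=M/K$. So for $|x-z|\leq3\rho_1$ and $y\in\B$, condition (b) for $j$ gives
\[
e^{-2BM}\leq G_{a,j+1}(x,y)/\psi(y-z)\leq e^{2BM}.
\]
With $\psi(y-z)$ in place of $G_{a,j+1}(x,y)$, the two integrals in \eqref{e.ratio} are exactly those of \eqref{e.Q1} for the witness for $j$. Hence \eqref{e.ratio} is at most $e^{(-8+4+1)BM}\leq e^{-M}$.
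\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.key}]
Consider a subset of $\mathcal J(v,\mathcal S)$ of diameter less than $2^{k+1}$. If $k\in\mathcal S$, its diameter is less than $2^k$ by Lemma~\ref{l.few}. In any case it is a union of two sets of diameter less than $2^k$. By induction, $|\mathcal J(v,\mathcal S)|\leq2^{N-|\mathcal S|}$.

By (c) and (f), only $O(N^2)$ values of $v$, and only sets with $|\mathcal S|\geq9N/10$, can occur. Also
\[
\sum_{m\leq N/10}\binom Nm2^m\leq18^{N/10}(1+\tfrac19)^N\leq(3/2)^N.
\]
Since $M\geq2N$, it follows that
\[
\sum_{i\in\mathcal I}\mu^i(\text{witnesses for }i)\leq CN^2\big[(3/2)^N+4^Ne^{-M}\big]\leq CN^2(3/2)^N.
\]
With $C_2=4C_A$ and $K$ large, this contradicts Lemma~\ref{l.many}.
\end{proof}

\subsection{Proof of Theorem~\ref{t.doubling}}

Put $\lambda_n=\kappa^n$, $T_n=T(\lambda_n)$, and
\[
\Delta_n=\log(T_n/T_{n-1}),\qquad F_n=D(\lambda_n,T_n)+\lambda_n\log T_n,\qquad K_n=F_n+\Delta_{n+1}.
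\]
These are finite by Lemma~\ref{l.pos}. We consider only $n$ so large that $\lambda_n\leq\lambda_0$ and $T_n\geq1$. Since $\Delta_n\geq2\log(1/\kappa)$, \eqref{e.prop} gives
\begin{equation}\label{e.rec}
F_{n+1}\leq\tfrac12F_n+C\Delta_{n+1}.
\end{equation}

Let $m$ be an integer, and let $K=\max(K_n,K_*)$, where $K_*$ is large depending on $m$ and $d$. We claim that
\begin{equation}\label{e.claim}
\Delta_{n+1}+\dots+\Delta_{n+m}\leq CK,
\end{equation}
with $C$ independent of $m$. This is clear if $\Delta_{n+j}\leq\sqrt K$ for $2\leq j\leq m$. Otherwise let $j\geq2$ be the first index with $\Delta_{n+j}>\sqrt K$. The preceding terms of \eqref{e.claim} sum to at most $2K$, so \eqref{e.rec} gives $K_{n+j-2}\leq K':=CK$. For large $K_*$ we have $\sqrt K\geq8\log K'$ and $K'\geq\kappa^{-m}$. Proposition~\ref{p.key}, applied with $\lambda_{n+j-2}$ and $K'$, then gives $T_{n+m}\leq e^{C_1K'}T_{n+j-2}$. This proves \eqref{e.claim}.

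By \eqref{e.rec} and \eqref{e.claim}, $K_{n+1}+\dots+K_{n+m-1}\leq C_3\max(K_n,K_*)$, with $C_3$ independent of $m$. Take $m\geq2C_3+1$. Then one of these terms is at most $\frac12\max(K_n,K_*)$. Restarting from that index and iterating, we get $\limsup K_n\leq C_3K_*$. In particular $\limsup\Delta_n$ is bounded in terms of $d$.\qed

\section{Doeblin condition on a large torus}\label{s.torus}

From now on, constants may depend on $R$ but not on $L$ or $t$. Write
\[
w_L=w(t_L)=L^2/t_L,\qquad\Xi_{s,t}=\sup_{x,y}|\log\G_{s,t}(x,y)|,\qquad\bar Z_{s,t}=\iint\G_{s,t},
\]
where the integrals are with respect to the uniform probability measure. By \eqref{e.w}, the bounds \eqref{e.tL} hold with $\alpha=2\chi/(1+\chi)$, and $w_L\geq cL^\alpha$.

\subsection{Estimates below the relaxation time}

\begin{proposition}\label{p.unif}
For each $K\geq1$ there are $c,C>0$ such that the following hold for $C\leq L\leq\infty$.
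\begin{itemize}
\item[(i)] $D(1\wedge\frac K{w(t)},t)\leq C$ for $1\leq t\leq Kt_L$.
\item[(ii)] $\EE\exp(K\Xi_{0,t}/w_L)\leq C$ for $L<\infty$ and $t_L\leq t\leq Kt_L$.
\item[(iii)] $\PP[\log Z_t\geq Kw(t)]\geq c$ for $C\leq t\leq Kt_L$. If $L<\infty$, then also $\PP[\log\bar Z_{0,t_L}\geq Kw_L]\geq c$.
\end{itemize}
In particular, $\Var\log Z_t\asymp w(t)^2$ for $C\leq t\leq Kt_L$, and $\Var\log\bar Z_{0,t_L}\asymp w_L^2$.
\end{proposition}

\begin{proof}
(i) Bounded times are covered by \eqref{e.local}. First let $L=\infty$. Theorem~\ref{t.doubling} and \eqref{e.prop} give
\[
D(\lambda_{n+1},T_{n+1})\leq\tfrac12D(\lambda_n,T_n)+C,
\]
so $D(\lambda_n,T_n)\leq C$. Given $t$, apply \eqref{e.prop} once more, starting from the largest $n$ with $\lambda_n\geq3K/w(t)$. For this $n$ we have $5T_n\leq t\leq CT_n$, and (i) follows.

The same proof works for finite $L$ once we know that
\begin{equation}\label{e.LamL}
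|\Lambda_L(\theta)|\leq C\Lambda(\theta)\qquad\text{for }1/(2w(Kt_L))\leq\theta\leq1.
\end{equation}
The upper bound on $\Lambda_L$ is \eqref{e.super}. For the lower bound, note that the law of $W_s[\sup|X|\leq L/4]$ is the same for the periodic noise and for the noise on $\R^d$. Mark the latter by a superscript $\infty$. Lemma~\ref{l.path} gives
\begin{equation}\label{e.transfer}
\EE W_s^\theta\geq\tfrac12\EE(W_s^\infty)^\theta\qquad\text{whenever $\theta L^2/s$ is large}.
\end{equation}
In the range of \eqref{e.LamL} we have $T(\theta)\leq C\theta L^2$, so we may take $s=\eps T(\theta)$ with a small constant $\eps$. By the case $L=\infty$ and Jensen's inequality, the right side of \eqref{e.transfer} is at least $c$. Now \eqref{e.super} gives \eqref{e.LamL}.

(ii) Use \eqref{e.S} with $\tau=t$ and $\theta=\lambda=K/w_L$. The cubes have side comparable to $L$. So $\sup\G_{0,t}\leq C\sum_{|z|\leq C}\sum_{z'}S^+(z,z')$ and $\inf\G_{0,t}\geq c\min_{|z|,|z'|\leq C}S^-(z,z')$, and (ii) follows from (i).

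(iii) Let $\theta=K'/w(t)$ with $K'$ large. Apply \eqref{e.Wlow} on $\R^d$ with $\lambda=\theta$ and $\tau=T(\theta)$. By (i), there is $k_0\geq4$, independent of $K'$, such that $\log\EE(W_s^\infty)^\theta\geq s\Lambda(\theta)/2$ for $s\geq k_0T(\theta)$. Choose $s\in[k_0T(\theta),2k_0T(\theta)]$ so that $t/s$ is an integer. For large $K'$, \eqref{e.transfer} applies. Superadditivity and \eqref{e.quad} then give
\[
\log\EE W_t^\theta\geq t\Lambda(\theta)/4\geq K'^2/4.
\]
By Jensen's inequality, the same bound holds for $Z_t$ and $\bar Z_{0,t}$. The moments of order $2\theta$ are bounded, by (i) and \eqref{e.flat} for $Z_t$, and by (ii) for $\bar Z_{0,t_L}$. The Paley--Zygmund inequality gives (iii).
\end{proof}

Fix $B\geq1$ such that $\PP[\Xi_{0,t_L}\leq Bw_L]\geq1/2$.

\subsection{Overlap of two polymers}

Let $P_{x,y}$ be the polymer measure on $\T_L^d$ from $(0,x)$ to $(3t_L,y)$. Define the overlap of two paths in the middle third by
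\[
\cR(X,X')=\int_{t_L}^{2t_L}R_L(X_r-X_r')dr.
\]

\begin{lemma}\label{l.overlap}
With probability at least $c>0$,
\[
P_{x,y}\otimes P_{x',y'}(\cR\leq w_L)\leq e^{-w_L}\qquad\text{for all }x,x',y,y'.
\]
\end{lemma}

\begin{proof}
Let $\bar Z=\bar Z_{t_L,2t_L}$ and $H=H_{t_L,2t_L}$. Let $\mu$ be the polymer measure on $[t_L,2t_L]$ with both ends free, and put $O=\int e^{-\cR}d\mu^{\otimes2}$. Then $\bar Z^2O$ is the average of $\exp(H(X)+H(X')-\cR(X,X'))$ over two independent Brownian paths with uniform starting points.

Up to the factor $e^{2\gamma t_L}$, this integrand is the normalized exponential of the Gaussian field $\int\xi(r,X_r)dr+\int\xi(r,X_r')dr$, indexed by pairs of paths. Since $R_L\geq0$, the covariance of this field can only decrease if $\xi$ is replaced by an independent copy in the second integral. So for $\theta\leq1$, Kahane's inequality and \eqref{e.chen} give
\begin{equation}\label{e.BK}
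\EE[\bar Z^{2\theta}O^\theta]\leq(\EE\bar Z^\theta)^2\leq e^{-\theta^2\Var\log\bar Z}\,\EE\bar Z^{2\theta}.
\end{equation}
The second inequality is $\Phi(2\theta)-\Phi(\theta)\geq\theta\Phi'(0)$.

Take $\theta=K/w_L$, and let $\mathcal A=\{O\leq e^{-(8B+2)w_L}\}$. Since $\Var\log\bar Z\geq cw_L^2$, for a large constant $K$ we have
\[
\EE[\bar Z^{2\theta};\mathcal A^c]\leq e^{(8B+2)K-cK^2}\EE\bar Z^{2\theta}\leq\tfrac12\EE\bar Z^{2\theta}.
\]
By the Cauchy--Schwarz inequality and Proposition~\ref{p.unif}(ii),
\[
\PP[\mathcal A]\geq\frac{(\EE\bar Z^{2\theta})^2}{4\,\EE\bar Z^{4\theta}}\geq c.
\]

Independently of $\mathcal A$, both $\Xi_{0,t_L}$ and $\Xi_{2t_L,3t_L}$ are at most $Bw_L$ with probability at least $1/4$. In that case, for all $x$ and $y$, the law of the middle third of the path under $P_{x,y}$ has density at most $e^{4Bw_L}$ with respect to $\mu$. The probability in the lemma is then at most $e^{(8B+1)w_L}O$.
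\end{proof}

\subsection{Exchanging the paths}

An encounter is useful only if the two paths are not moving too fast. We call $0=s_0<\dots<s_m=3t_L$ a \emph{grid} if all its steps lie in $[1,4]$.

\begin{lemma}\label{l.grid}
Fix $\eps>0$. For $L$ large and any grid, the following hold with probability at least $1-1/L$.
\begin{itemize}
\item[(i)] For all $x,y$, with $P_{x,y}$-probability at least $1-1/L$, all the steps $|X_{s_{k+1}}-X_{s_k}|$ are at most $C_4\sqrt{\log L}$.
\item[(ii)] Suppose that $x,x'$ are within distance $r_0$ of each other, and that both are within $C_4\sqrt{\log L}+r_0$ of $y$ and of $y'$. Then, for every $k$, the kernel $\G=\G_{s_k,s_{k+1}}$ satisfies
\[
L^{-9\eps}\leq\frac{\G(x,y)\G(x',y')}{\G(x,y')\G(x',y)}\leq L^{9\eps}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We have $L\leq3t_L\leq L^2$ and $w(t)\leq C\sqrt t$. Use Proposition~\ref{p.unif}(i), periodicity, and a union bound over pairs of unit cubes. With probability at least $1-1/(2L)$,
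\begin{equation}\label{e.rough}
|\log W_{s_j,s_k}(x,y)|\leq C\sqrt{k-j}\,\log(L+|x-y|)\qquad\text{for all }j<k,\ x,y\in\R^d.
\end{equation}
By \eqref{e.local} with $|q|$ large, with the same probability $C$ can be replaced by $\eps$ when $k=j+1$. We work on these two events.

Each kernel value in (ii) is then within a factor $L^{2\eps}$ of $L^d$ times the heat kernel at the nearest image. The cross ratio of these heat kernels is $e^{O(\sqrt{\log L})}$, because $x$ and $x'$ are close. This proves (ii).

For (i), lift the path to $\R^d$. Some image of $y$ lies within $3\sqrt d\,t_L$ of $x$. So by \eqref{e.rough}, the mean velocity on $[0,3t_L]$ is at most $2\sqrt d$, except with probability $e^{-ct_L}$.

Now bisect the set of indices repeatedly. Condition on the positions at $s_j$ and $s_k$, assumed to be at distance at most $L^3$. Let $z$ be the deviation from the linear interpolation at the middle index. By \eqref{e.rough}, its density is at most $(2L^3+|z|)^{C\sqrt{k-j}}$ times the corresponding density for a Brownian bridge. Hence $|z|\leq C(k-j)^{3/4}\sqrt{\log L}$, except with probability $L^{-4}$. The mean velocities on the two halves then differ from the one on $[s_j,s_k]$ by at most $C(k-j)^{-1/4}\sqrt{\log L}$. Along successive bisections these errors sum to at most $C\sqrt{\log L}$, which also justifies the assumed bound on distances. There are at most $L^2$ bisections, so (i) follows.
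\end{proof}

\subsection{Proof of Theorem~\ref{t.doeblin}}

Choose $\eps$ so that $p=L^{-9\eps}$ satisfies $pw_L\to\infty$. For a kernel $\G$, put
\[
\G^\pm(x,x';y,y')=\G(x,y)\G(x',y')\pm\G(x,y')\G(x',y).
\]
As kernels on pairs of points, $(\G_1\G_2)^\pm=\frac12\G_1^\pm\G_2^\pm$.

Fix $x,x',y,y'$ and let $\G=\G_{0,3t_L}$. Let $\langle\cdot\rangle$ be the expectation for the mixture of $P_{x,y}\otimes P_{x',y'}$ and $P_{x,y'}\otimes P_{x',y}$, with weights proportional to the two terms of $\G^+$. For any grid, the normalized product of the kernels $\G^+_{s_k,s_{k+1}}$ is the law of the unordered pairs $\{X_{s_k},X'_{s_k}\}$ under $\langle\cdot\rangle$.

We always have $|\G^-_{s_k,s_{k+1}}|\leq\G^+_{s_k,s_{k+1}}$. In the situation of Lemma~\ref{l.grid}(ii), this improves by a factor $1-p$. So whenever the conclusions of that lemma hold for the grid,
\begin{equation}\label{e.det}
\frac{|\G^-|}{\G^+}\leq\frac2L+\Big\langle\prod_{0<k<m}\big(1-p\,1\{\mathrm{dist}(X_{s_k},X'_{s_k})\leq r_0\}\big)\Big\rangle.
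\end{equation}

We now take the grid at random, independently of the noise. Choose a parity by a fair coin. For each integer $j\in[1,3t_L-2]$ of that parity, put one uniform point in $[j,j+1]$, independently, and add the endpoints $0$ and $3t_L$.

If $\cR(X,X')>w_L$, the paths are within distance $r_0$ for a time at least $w_L/R(0)$. One of the two parities covers half of this time. Hence the average over grids of the product in \eqref{e.det} is at most $\frac12+\exp(-pw_L/2R(0))$.

By Fubini's theorem and Markov's inequality, with probability at least $1-L^{-1/2}$ the conclusions of Lemma~\ref{l.grid} hold for all but a fraction $L^{-1/2}$ of the grids. Intersect this event with the event of Lemma~\ref{l.overlap}, and average \eqref{e.det} over the grid. For $L$ large, we obtain $|\G^-|/\G^+\leq\frac12+o(1)\leq\frac23$, simultaneously for all $x,x',y,y'$. This is the asserted bound.\qed

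\section{Proofs of Theorem~\ref{t.relax} and Theorem~\ref{t.cross}}\label{s.proofs}

\subsection{Relaxation}

We have already proved \eqref{e.tL}. Recall Birkhoff's theorem \cite{Bir} on the distance $\osc\log(f/f')$ between positive functions. No positive kernel increases this distance. A kernel whose cross ratios are at most $5$ contracts it by the factor $q=\tanh(\frac14\log5)$, and maps all positive measures into a set of diameter at most $\log5$. For probability densities, the distance dominates $\|\log f-\log f'\|_\infty$.

Divide $[0,t]$ into intervals of length $3t_L$. Let $k$ be the number of them on which the event of Theorem~\ref{t.doeblin} occurs. These events are independent, so the left side of \eqref{e.sync} is at most $C\EE q^k\leq Ce^{-ct/t_L}$. Drawing $\nu'$ from $\pi_L$ gives the upper bound on $\delta_L$.

For the lower bound, take $F(\nu)=\nu(\B(0,L/8))$. The law $\pi_L$ is translation invariant by uniqueness, so $\int Fd\pi_L\leq1/4$. By Lemma~\ref{l.path} and Proposition~\ref{p.unif}(i),
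\[
\EE F(u(t;\delta_0))\geq1-Ce^{-cL^2/(tw(t))}\geq3/4,\qquad1\leq t\leq ct_L.
\]
This proves Theorem~\ref{t.relax}.\qed

\subsection{Variance and central limit theorem}

Let $F_{s,t}=\log\bar Z_{s,t}$, and let $\tilde F_{s,t}=F_{s,t}-\EE F_{s,t}$. If $[a,a']\subset[s,t]$, then $|F_{s,t}-F_{s,a}-F_{a',t}|\leq\Xi_{a,a'}$. For $t\geq t_L$, this and the analogous bound for $Z_t$ give
\begin{equation}\label{e.add}
|F_{0,2t}-F_{0,t}-F_{t,2t}|\leq2\Xi_{t,t+t_L},\qquad|\log Z_t-F_{0,t}|\leq2\Xi_{0,t_L}.
\end{equation}
Let $m$ be a power of two, and apply the first bound repeatedly to $[0,mt]$. The errors in each generation are independent, and have $L^4$ norm at most $Cw_L$. Summing over the generations,
\begin{equation}\label{e.iid}
\Big\|\tilde F_{0,mt}-\sum_{j<m}\tilde F_{jt,(j+1)t}\Big\|_4\leq Cw_L\sqrt m,\qquad|\EE F_{0,mt}-m\EE F_{0,t}|\leq Cw_Lm.
\end{equation}
Starting from times in $[t_L,2t_L]$, this shows that
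\begin{equation}\label{e.four}
\|\tilde F_{0,t}\|_4\leq Cw_L\sqrt{t/t_L},\qquad t\geq t_L.
\end{equation}
So for fixed $L$, the first two moments converge in \eqref{e.GK}. Letting $m\to\infty$ in \eqref{e.iid}, we get $\sigma_L^2\leq Cw_L^2/t_L$ and
\begin{equation}\label{e.moments}
|\EE F_{0,t}-(\gamma-\gamma_L)t|+\big|\|\tilde F_{0,t}\|_2-\sigma_L\sqrt t\big|\leq Cw_L,\qquad t\geq t_L.
\end{equation}

For the lower bound on $\sigma_L$, consider an interval of length $3t_L$, with kernel $\G$. If $\Xi\leq Bw_L$ on each third, then $\sup\log\G\leq3Bw_L$. If this holds on the outer thirds and $\log\bar Z\geq(5B+1)w_L$ on the middle one, then $\inf\log\G\geq(3B+1)w_L$. By Proposition~\ref{p.unif}, both events have probability at least $c$.

Changing the noise in this interval from the first event to the second raises $F_{0,t}$ by at least $w_L$, whatever the remaining noise is. So the conditional expectation of $\tilde F_{0,t}$ given the noise in the interval has variance at least $cw_L^2$. For disjoint intervals these are projections onto orthogonal subspaces. Hence $\sigma_L^2\geq cw_L^2/t_L$.

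Since $w_L^2/t_L=L^4/t_L^3$, the first claim of Theorem~\ref{t.cross}(i) is proved. Part (ii) follows from Proposition~\ref{p.unif} when $t\leq Kt_L$, and from \eqref{e.add} and \eqref{e.moments} when $t\geq Kt_L$, for a large constant $K$.

Now let $t/t_L\to\infty$, and cut $[0,t]$ into $m\asymp\sqrt{t/t_L}$ equal parts. The errors in \eqref{e.add}, \eqref{e.iid} and \eqref{e.moments} are $o(\sigma_L\sqrt t)$. By \eqref{e.four}, Lyapunov's theorem applies to the $m$ independent summands. This proves the first half of (iii).

\subsection{Stationary width}

Let $u(t)$ be a stationary solution. Then $\osc\log u(t_L)\leq2\Xi_{0,t_L}$, which gives the upper bound in (i). Comparing $u$ with the solution from flat initial data gives
\[
\osc h(s,\cdot)\leq\osc\log u(0)+\osc\log u(s).
\]
Take $s=\eps t_L$, and two points $x_1,x_2$ at distance $L/2$. Restrict the paths in the Feynman--Kac formula for $h(s,x_j)$ to $\B(x_j,L/8)$. This produces two independent variables. By Lemma~\ref{l.path}, they are within $\log2$ of $h(s,x_1)$ and $h(s,x_2)$, outside an event of probability $Ce^{-c/\eps}$.

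Proposition~\ref{p.unif} applies at time $s$ with constants independent of $\eps$. Parts (i) and (iii) therefore show that, for small fixed $\eps$, we have $h(s,x_1)-h(s,x_2)\geq w(s)$ with probability at least $c$. Since $w(s)\geq\sqrt\eps\,w_L$, the lower bound in (i) follows.

\subsection{Failure of the central limit theorem}

Let $t,L\to\infty$ with $t\leq Kt_L$, and write $w=w(t)$. Suppose that $(\log Z_t-\EE\log Z_t)/w\Rightarrow N(0,v)$ along a sequence. By (ii), it suffices to exclude this for $v>0$. By Proposition~\ref{p.unif}(i), exponential moments converge and $|\EE\log Z_t|\leq Cw$. So for each fixed $a\in\R$,
\begin{equation}\label{e.gauss}
|\log\EE Z_t^{a/w}-va^2/2|\leq C|a|+o(1).
\end{equation}
We will show that the negative moments are smaller than this.

Let $s=\eps t$ and $\ell=\min(L,\sqrt{tw})$, so that $\ell\asymp\sqrt{tw}$. Below, $c$ and $C$ may depend on $\eps$ and $K$, but not on $a$. Let $\B_1,\B_2$ be the balls of radius $\ell/8$ centered at $\pm\ell e_1/4$. Let $Z^{(j)}$ be the partition function on $[s,t]$ of the paths that stay in $\B_j$, integrated over the starting point. These two variables are independent, and
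\begin{equation}\label{e.tube}
Z_t\geq e^{-Cw}\,W^{(j)}Z^{(j)},\qquad j=1,2.
\end{equation}
Here $W^{(j)}$ is an average of $W_{0,s}(0,x)$ over $x$, with weights determined by the noise after time $s$.

By \eqref{e.gauss}, \eqref{e.tube} and Jensen's inequality, for $a>0$,
\begin{equation}\label{e.tubeup}
\log\EE(Z^{(j)})^{a/w}\leq va^2/2+Ca+o(1).
\end{equation}
We also have $\EE(Z^{(j)})^{1/w}\geq c$. To see this, divide $[s,t]$ into $m$ equal parts. Keep the paths that are within $\ell/16$ of the center of $\B_j$ at the division times, and within $\ell/16$ of the linear interpolation in between. Jensen's inequality and shear invariance give the lower bound
\[
c\,\big(\EE W_{(t-s)/m}[\sup|X|\leq\ell/16]^{1/w}\big)^m.
\]
For a large constant $m$, this is bounded below, by Lemma~\ref{l.path} and Proposition~\ref{p.unif}(i).

Apply \eqref{e.chen} to $Z^{(j)}$. First, $\EE\log Z^{(j)}\geq2\Phi(1/w)-\Phi(2/w)\geq-Cw$. Next, compare $\Phi(\theta)\geq\Phi(0)+\theta\Phi'(0)$ with \eqref{e.tubeup} and let $a\to\infty$. This gives $\limsup w^{-2}\Var\log Z^{(j)}\leq v$. The same tangent inequality for $\theta<0$ then yields
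\[
\log\EE(Z^{(j)})^{-a/2w}\leq va^2/8+Ca+o(1).
\]
Likewise, by \eqref{e.w} and Proposition~\ref{p.unif}(i), $\log\EE W_s^{-a/w}\leq C'\eps^{2\chi}a^2+Ca$, where $C'$ does not depend on $\eps$.

Take the geometric mean of the two bounds in \eqref{e.tube}. Using independence, and then the Cauchy--Schwarz and Jensen inequalities for the factors $W^{(j)}$, we obtain
\[
\log\EE Z_t^{-a/w}\leq(v/4+C'\eps^{2\chi})a^2+Ca+o(1).
\]
For $\eps$ small and then $a$ large, this contradicts \eqref{e.gauss}. Theorem~\ref{t.cross} is proved.\qed

\appendix

\section{Technical lemmas on the polymer path}

\begin{lemma}\label{l.path}
Let $\theta\in(0,1]$, let $J\subset[0,t]$ be an interval, and let $A=\{\diam X(J)>\rho\}$. For every $L$, with constants depending only on $d$,
\[
\EE Z_t[A]^\theta\leq Ce^{-c\theta\rho^2/|J|}\,\EE Z_t^\theta.
\]
The same holds for $W_t$ when $J=[0,t]$. For $t\geq1$, we also have
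\[
\EE\big[Z_t[A]/Z_t\big]\leq C\exp\big(D(\theta,t)-c\theta\rho^2/|J|\big).
\]
\end{lemma}

\begin{proof}
Let $\phi$ be a unit vector in the Cameron--Martin space of the Brownian motion, or of the bridge. The indicator of $\{\int\dot\phi\cdot dX>a\}$ is at most $\exp(a\int\dot\phi\cdot dX-a^2)$. By the Cameron--Martin formula and shear invariance,
\[
\EE Z_t[\textstyle\int\dot\phi\cdot dX>a]^\theta\leq e^{-\theta a^2/2}\,\EE Z_t^\theta,
\]
and likewise for $W_t$. Expand $X$ on $J$ in the Faber--Schauder basis. There are at most $C2^k$ coefficients in generation $k$. If, for every $k$, all of them are at most $(k+1)a$ in absolute value, then $\diam X(J)\leq Ca\sqrt{|J|}$. Take $a=c\rho/\sqrt{|J|}$. We may assume $\theta a^2\geq1$, and summing the bounds over all coefficients gives the first claim.

For the last claim, use $Z_t[A]/Z_t\leq(Z_t[A]/Z_t)^{\theta/2}$, the Cauchy--Schwarz inequality and \eqref{e.flat}.
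\end{proof}

\begin{lemma}\label{l.density}
Let $\QQ$ be the joint law of the noise and the polymer on $[0,t]$, and let $1\leq a\leq t-1$. There is $C_R$, depending only on $R$, such that every positive continuous function $\varphi$ determined by the noise satisfies
\[
\EE_\QQ\Big(\varphi(X_a)\Big/\int_{\square(X_a)}\varphi\Big)^{1/2}\leq C_R.
\]
\end{lemma}

\begin{proof}
Let $\varrho$ be the density of $X_a$ given the noise. By the Cauchy--Schwarz inequality on each unit cube, the left side is at most $\EE\sum_\square\|\varrho\|_{L^2(\square)}$. There is a probability measure $m$, determined by the noise outside $[a-1,a+1]$, such that
\[
\varrho(x)=\frac{\int p_{1/2}(x-\frac{y+y'}2)\,W_{a-1,a}(y,x)W_{a,a+1}(x,y')\,m(dy,dy')}{\int W_{a-1,a+1}(y,y')\,m(dy,dy')}.
\]
Let $\bar\varrho$ be the same expression with every $W$ replaced by $1$. The Cauchy--Schwarz and Jensen inequalities, with \eqref{e.local}, give $\EE[\varrho(x)^2\mid m]\leq C\bar\varrho(x)^2$. Finally, $\bar\varrho$ is a mixture of translates of $p_{1/2}$, so $\sum_\square\|\bar\varrho\|_{L^2(\square)}\leq C$.
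\end{proof}

\end{document}
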